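\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\mathsf g}
\newcommand{\h}{\mathsf h}
\newcommand{\diag}{\mathrm{diag}}

\title{Tracy--Widom distributions with rational $\beta$\\ and matrix Painlev\'e systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Tracy--Widom distributions with $\beta=1,2,4$ are expressed by the Hastings--McLeod solution $u$ of the second Painlev\'e equation. We prove that for every rational $\beta=2a/b$ the distribution satisfies a linear differential equation of order at most $ab$, with coefficients algebraic in $u$, $u'$ and the independent variable. We treat the soft edge limit as a degeneration of linear systems. It ends at a Lax pair of the second matrix Painlev\'e system of size $b$, with explicit Stokes data. For even $\beta$ we write down the equation and its boundary condition. For irrational $\beta$ there is no such Lax pair.
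\end{abstract}

\tableofcontents

\section{Introduction}

The second Painlev\'e equation $u''=tu+2u^3$ has a unique solution with $u\sim\mathrm{Ai}(t)$ as $t\to+\infty$. It is called the Hastings--McLeod solution, and it is smooth and positive on $\R$. Put $\sigma=\int_t^\infty u^2=u'^2-tu^2-u^4$. Tracy and Widom \cite{TW1,TW2} found that the largest eigenvalues of the three classical Gaussian ensembles have the limit laws
\[
F_2(t)=e^{-\int_t^\infty\sigma},\quad
F_1(t)=F_2(t)^{\frac12}e^{-\frac12\int_t^\infty u},\quad
F_4(2^{-\frac23}t)=F_2(t)^{\frac12}\cosh\Big(\frac12\int_t^\infty u\Big).
\]

The distribution $F_\beta$ exists for every $\beta>0$. We recall its definition, writing $\kappa=\beta/2$. Let $J$ be the random tridiagonal matrix of Dumitriu and Edelman \cite{DE}. Its eigenvalues $\lambda_1>\dots>\lambda_N$ have density proportional to $|\Delta(\lambda)|^{2\kappa}\prod e^{-\lambda_i^2/2}$, where $\Delta$ is the Vandermonde product. Add $\theta$ to the entry $J_{11}$, and let $G^N_k(\theta)$ be the probability that the new matrix has exactly $k$ eigenvalues above $\tau$. Set
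\begin{equation}\label{scale}
\varepsilon=(N\kappa-1)^{-1/3},\qquad
\tau=\varepsilon^{-3/2}(2+\varepsilon^2t),\qquad
\theta=\varepsilon^{-3/2}(1-\varepsilon x).
\end{equation}
By Ram\'irez, Rider and Vir\'ag \cite{RRV} and Bloemendal and Vir\'ag \cite{BV}, for real $t,x$ there are limits
\begin{equation}\label{limits}
G_k(t,x)=\lim_{N\to\infty}G^N_k(\theta),\qquad
E_k(t)=\lim_{N\to\infty}G^N_k(0)=\lim_{x\to+\infty}G_k(t,x),
\end{equation}
and $E_0(t)=F_\beta(\kappa^{-2/3}t)>0$. Moreover $G_0$ increases in $x$ from $0$ to $E_0(t)$ and satisfies
\begin{equation}\label{pde}
\D G_0=0,\qquad \D=\kappa\partial_t+\partial_x^2+(t-x^2)\partial_x .
\end{equation}

Does $F_\beta$ have a Painlev\'e description for other values of $\beta$? In \cite{BV} the cases $\beta=2,4$ were recovered from (\ref{pde}) with the Lax pair of Baik and Rains \cite{BR}. Rumanov \cite{Ru1} constructed Lax pairs compatible with (\ref{pde}) for even $\beta$, governed by a Calogero--Painlev\'e system, and proposed that they describe $G_0$. For $\beta=6$ he reduced this system to the second Painlev\'e equation and an auxiliary equation \cite{Ru2}. Grava, Its, Kapaev and Mezzadri \cite{GIKM} justified the resulting formula under an assumption on the auxiliary equation; see \cite{Li,IP} for further work on $\beta=6$. The Calogero--Painlev\'e systems were related to matrix Painlev\'e systems in \cite{BCR}. To our knowledge, no Painlev\'e description of $F_\beta$ has been proved for $\beta\notin\{1,2,4,6\}$.

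The aim of this paper is to give one for all rational $\beta$. We write $\kappa=a/b$ in lowest terms.

\begin{thm}\label{main}
The functions $E_k(b^{-2/3}T)$, $0\le k<b$, and in particular $F_\beta(a^{-2/3}T)$, are entire. They satisfy a common homogeneous linear differential equation of order at most $ab$ whose coefficients are algebraic over $\C(T,u(T),u'(T))$. Hence they also satisfy a homogeneous linear equation with coefficients in $\C[T,u,u']$.
\end{thm}

Behind this theorem is the following Lax pair, with blocks of size $b$:
\begin{equation}\label{lax}
\frac{\partial Y}{\partial x}=
\begin{pmatrix}UR&-xU-U'\\-xR+R'&x^2-t-RU\end{pmatrix}Y,\qquad
\frac{\partial Y}{\partial t}=
\begin{pmatrix}0&U\\R&-x\end{pmatrix}Y.
\end{equation}
Its compatibility condition is a form of the second matrix Painlev\'e system:
\begin{equation}\label{mp}
U''=tU+2URU,\qquad R''=tR+2RUR.
\end{equation}

\begin{thm}\label{laxthm}
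{\rm(1)} Let $\kappa=a/b$. Near every real $t$ there is a fundamental solution $Y$ of a Lax pair {\rm(\ref{lax})}, with the Stokes data {\rm(\ref{stokes})}, such that $G_0,\dots,G_{b-1}$ are the first $b$ entries of $\mathbf pY$. Here $\mathbf p$ is a row vector, polynomial in $x$. As functions of $x$, these $G_k$ satisfy a scalar equation of order $2b$ with at most $a$ finite singular points, all apparent.

{\rm(2)} If $\kappa$ is irrational, then $G_0$ is not a component of a solution of any Lax pair that is rational in $x$ and holomorphic for $t$ near a real point.
\end{thm}

For $b=1$, part (1) gives the second order equation that Rumanov proposed. In this case Theorem~\ref{main} becomes explicit. Define $\rho=\sum_{j\ge1}\rho_jx^{-j}$ by
\[
\rho_1=u,\qquad \rho_{j+1}=-\rho_j'-u\sum_{i=1}^{j-1}\rho_i\rho_{j-i}.
\]
For unknowns $Z(t)$ and $r=\sum_{j=0}^{\kappa-2}r_j(t)x^j$ put $p=Z-[r\rho]_+$, where $[\ ]_+$ is the polynomial part in $x$. Consider the linear system of rank $\kappa$
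\begin{equation}\label{even}
\begin{aligned}
\kappa Z'&=\sigma Z-\textstyle\sum_j\rho_{j+1}r_j,\\
\kappa r_t&=-r_{xx}-(x^2-t-2u^2)r_x+\big((\kappa-2)x+\sigma\big)r-(\kappa-1)up+2(xu+u')p_x .
\end{aligned}
\end{equation}

\begin{thm}\label{eventhm}
Let $\kappa\ge2$ be an integer. The system {\rm(\ref{even})} has exactly one solution such that, as $t\to+\infty$, $Z\to1$ and $r_j=O(t^Ce^{-\frac23t^{3/2}})$ for some $C$. For this solution $Z(t)=F_{2\kappa}(\kappa^{-2/3}t)$.
\end{thm}

For $b>1$ the Lax pair and its Stokes data are explicit, but we have no closed form for the equation of Theorem~\ref{main}.

Our method resembles that of Kawakami \cite{K}. He obtains ramified Lax pairs of matrix Painlev\'e systems by degenerating a Hukuhara--Turrittin--Levelt (HTL) form, sending an exponent to infinity while the variable is rescaled. He then relates them to unramified pairs by the Laplace transform. The soft edge limit is a degeneration of this kind. For finite $N$, the averages of $\prod(z-\lambda_i)^{-\kappa}$ with a fixed number of eigenvalues above $\tau$ have a regular singularity at $z=\tau$. At infinity they involve the factors $1$ and $e^{-z^2/2}$, with exponents close to $\mp N\kappa$. In terms of singularity patterns, the scheme is
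\[
\begin{array}{ccccl}
3+1&\xrightarrow{\ N\to\infty\ }&\frac52+1&\quad&(\text{variable }z)\\[2pt]
\updownarrow&&\updownarrow&&(\text{Laplace transform})\\[2pt]
3+1&\xrightarrow{\ N\to\infty\ }&4&&(\text{variables }\theta,\ x).
\end{array}
\]
We compute the Stokes data in the upper left corner and make the estimates along the lower row. The block size stays equal to $b$ for all large $N$ because $\sin\pi\kappa b=0$. Such truncations are familiar for integrals of Dotsenko--Fateev type at roots of unity \cite{FW}.

The sections are arranged as follows. Section~\ref{sec:stokes} describes the limiting linear system. Section~\ref{sec:deg} carries out the Laplace transform and the degeneration. Theorems~\ref{laxthm} and~\ref{eventhm} are proved in Section~\ref{sec:lax}. Theorem~\ref{main} is proved in Section~\ref{sec:red}, using a duality between $\kappa$ and $1/\kappa$ from Appendix~\ref{sec:dual}.

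\section{HTL forms and Stokes data}\label{sec:stokes}

Let $\kappa=a/b$, $\omega=e^{\pi i\kappa}$ and $\varphi=x^3/3-tx$. We construct a linear system of rank $2b$ whose only singular point is $x=\infty$, with HTL form $\diag(0\cdot I_b,\,(x^2-t+\kappa/x)I_b)$.

\subsection{The Stokes data}

Take symbols $\g_k,\h_k$ with $\g_0=\h_0$. Let $V$ be the vector space of dimension $2b$ with basis
\[
\g_0,\dots,\g_{b-1},\quad \h_1,\dots,\h_{b-1},\quad \h_b-\omega^b\g_b .
\]
Since $\omega^b=\omega^{-b}$, the following vectors lie in $V$ for $0\le k<b$:
\begin{gather*}
v_0^k=\g_k,\qquad v^k_{\pm1}=\h_{k+1}-\omega^{\pm(k+1)}\g_{k+1},\\
v^k_{\pm2}=\omega^{\mp k}\h_k-\omega^{\mp(k+1)}v^k_{\pm1},\qquad v^k_{\pm3}=\omega^{\pm1}\h_k .
\end{gather*}
Let $V_j$ be the span of $v_j^0,\dots,v_j^{b-1}$. Then $V=V_j\oplus V_{j+1}$ for each $j$. With $s_k=2i\sin\pi\kappa k$ and $v_{\pm1}^{-1}=0$ we have
\begin{equation}\label{stokes}
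\begin{aligned}
v_1^k-v_{-1}^k&=-s_{k+1}\g_{k+1},&
v^k_{\pm2}-v_0^k&=\omega^{\mp k}v_{\pm1}^{k-1}-\omega^{\mp(k+1)}v^k_{\pm1},\\
v_2^k-v_{-2}^k&=s_{k+1}\h_{k+1}-s_k\h_k,\quad&
v^k_{\pm3}-v^k_{\pm1}&=\omega^{\pm(k+1)}v^k_{\pm2}.
\end{aligned}
\end{equation}
As $s_b=0$, the right-hand sides lie in $V_0$, $V_{\pm1}$, $V_3$ and $V_{\pm2}$. We also see that
\begin{equation}\label{general}
V_0\cap V_2=0,\qquad V_1+V_3=V.
\end{equation}

Let $\ell_0,\ell_{\pm1},\ell_{\pm2},\ell_{\pm3}$ be the rays $\arg x=0,\pm\frac\pi5,\pm\frac{2\pi}3,\pm\pi$. The function $e^\varphi$ decays on the odd rays and grows on the even ones. For $|j|\le2$ let $S_j$ be the closed sector between $\ell_{j-1}$ and $\ell_{j+1}$, and let $S_{\pm3}$ lie between $\ell_{\pm2}$ and $\ell_{\pm3}$.

\begin{df}
For a linear map $\Psi$ from $V$ to the entire functions of $x$, define two piecewise holomorphic vectors
\[
\Psi^{\rm ev}=(\Psi(v_j^k))_k\ \text{ on }S_j\ (j\text{ even}),\qquad
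\Psi^{\rm od}=e^{-\varphi}(\Psi(v_j^k))_k\ \text{ on }S_j\ (j\text{ odd}).
\]
For $d_1\in\mathbb Z$ and $d_2\in\kappa+\mathbb Z$, let $W_t(d_1,d_2)$ be the space of those $\Psi$ with $\Psi^{\rm ev}=O(x^{d_1})$ and $\Psi^{\rm od}=O(x^{d_2})$. Let $\M_t$ be the union of these spaces. \qed
\end{df}

Note that $x^{-\kappa}\Psi^{\rm od}$ has no jump on the negative axis. We apply the existence theorem of Birkhoff, Sibuya and Malgrange \cite{Si,Ma} to (\ref{stokes}). Locally in $t\in\C$, it gives an invertible matrix $Y_\infty$, holomorphic in $t$ and in large $x$, whose rows are linear forms on $V$, such that
\[
\big(Y_\infty(v_j),Y_\infty(v_{j'})\big)\sim(I+Y_1x^{-1}+\cdots)\,\diag(I_b,\,x^\kappa e^\varphi I_b)
\]
on $S_j\cap S_{j'}$ for $j$ even and $j'=j\pm1$. The series is the same in all sectors, and the expansion is uniform in $t$.

Thus $\Psi\in\M_t$ if and only if $\Psi Y_\infty^{-1}$ is meromorphic at $\infty$. It follows that $W_t(d_1,d_2)$ is the space of sections of a vector bundle on $\mathbb P^1$ of rank $2b$ and degree $b(d_1+d_2)$, depending holomorphically on $t$. Also $\M_t$ is a free $\C[x]$-module of rank $2b$ with the connection $\partial_x$, and $\partial_t$ acts on the family. Replacing $\kappa$ by $\kappa+1$ and $\h_k$ by $(-1)^k\h_k$ preserves every $V_j$. Therefore \emph{$\M_t$ depends only on $\kappa$ modulo $1$}.

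\subsection{Solutions of bounded order}

\begin{prop}\label{irr}
{\rm(1)} The connection $\M_t$ is irreducible. In particular every nonzero $\Psi\in\M_t$ is injective on $V$.

{\rm(2)} Put $d=b(d_1+d_2+2)$. The Wronskian of the $2b$ components of a nonzero $\Psi\in W_t(d_1,d_2)$ is $e^{b\varphi}$ times a nonzero polynomial of degree at most $d$.

{\rm(3)} The dimension of $W_t(d_1,d_2)$ is $0$ if $d<0$, and $d$ if $d>0$.
\end{prop}

\begin{proof}
(1) Suppose that a subquotient contains the factor $x^\kappa e^\varphi$ exactly $m$ times. Its determinant has no finite singularity, so $m\kappa\in\mathbb Z$ and $m\in\{0,b\}$. Hence, if $\M_t$ is reducible, it has a nonzero submodule or quotient that is regular at $\infty$, and so trivial. A trivial submodule contains a constant $\Psi\ne0$, which must vanish on $V_1+V_3$. A trivial quotient gives $v\neq0$ with all $\Psi(v)$ polynomial, so $v\in V_0\cap V_2$. Both contradict (\ref{general}). For $v\ne0$ the set $\{\Psi:\Psi(v)=0\}$ is a proper submodule, hence zero.

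(2) The Wronskian of $b$ series of degree at most $d_i$ has degree at most $bd_i-b(b-1)$, because their degrees may be taken distinct. The two blocks together contribute a further factor $\varphi'^{\,b^2}e^{b\varphi}$. The degrees add up to $d$.

(3) The first case follows from (2). The Euler characteristic of the bundle is $d$. By Serre duality its $H^1$ is dual to the analogous space for the dual connection, with orders $(-d_1-2,-d_2-2)$. This space vanishes for $d>0$ by the same Wronskian count.
\end{proof}

We put $W_t=W_t(0,\kappa-2)$. These spaces form a holomorphic vector bundle of rank $a$ over the $t$-plane.

\section{Laplace transform and degeneration}\label{sec:deg}

In this section we prove the following.

\begin{thm}\label{key}
For every real $t$ there is $\Psi_t\in W_t$ with $\Psi_t(\g_k)=G_k(t,x)$ for $0\le k<b$.
\end{thm}

\subsection{Integrals for finite $N$}

Until Section~\ref{sec:limit} we fix $N$ and $\tau$ and let $\kappa$ vary, with $\nu=N\kappa$ and $\mathrm{Re}\,\nu>1$. The points $\mu_i=\lambda_i-\tau$ have the ordered density $c_N|\Delta(\mu)|^{2\kappa}\prod w(\mu_i)$, where $w(\mu)=e^{-\mu^2/2-\tau\mu}$. For $0\le k<N$ and $y\notin\R$ put
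\[
\psi_k(y)=c_N\sin\pi\kappa\int_0^1\frac{w(sy)\,ds}{(1-s)^{\kappa}}
\int|\Delta(\mu)|^{2\kappa}\prod_{j=1}^{N-1}
\frac{(1-sy/\mu_j)^{2\kappa}}{(1-y/\mu_j)^{\kappa}}\,|\mu_j|^\kappa w(\mu_j)\,d\mu_j .
\]
The inner integral is over $\mu_1>\dots>\mu_k>0>\mu_{k+1}>\dots>\mu_{N-1}$, with principal branches. At $s=1$ the outer integral is defined by continuation in $\kappa$, and $\sin\pi\kappa$ cancels its poles.

For real $y$ and $1/N<\kappa<1$ let $n(y)=\#\{i:\mu_i>y\}$ and
\[
\langle\,\cdot\,\rangle_k=\mathbb E\Big[\ \cdot\ \prod_{i=1}^N|y-\mu_i|^{-\kappa};\ n(0)=k\Big].
\]
The density is $O(\prod e^{-\mu_i^2/4})$, so $\langle1\rangle_k=O((1+|y|)^{-\nu})$ is integrable in $y$.

\begin{lem}\label{psi}
The function $\psi_k$ is entire in $y$ and holomorphic in $\kappa$, and
\begin{equation}\label{psibound}
|\psi_k(y)|\le C(1+|y|)^C\max_{0\le s\le1}|w(sy)|.
\end{equation}
For $1/N<\kappa<1$,
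\begin{equation}\label{real}
|y|^{1-\kappa}\psi_k(y)=
\begin{cases}
\langle\sin\pi\kappa(n(y)-k)\rangle_k&(y<0),\\
\langle\sin\pi\kappa(k+1-n(y))\rangle_{k+1}&(y>0).
\end{cases}
\end{equation}
For integer $\kappa$, $\psi_k$ is divisible by $y^{\kappa-1}$.
\end{lem}

\begin{proof}
Rotate the two half-lines of integration by $\pi/8$, away from the half-plane containing $y$. This continues $\psi_k$ from either half-plane across $\R\setminus\{0\}$. On the rotated lines the $j$-th factor, without $w(\mu_j)$, is $O((|y|+|\mu_j|)^{\mathrm{Re}\,\kappa})$. So are its $s$-derivatives for $s\ge\frac12$. This proves (\ref{psibound}) and the holomorphy in $\kappa$.

Let $1/N<\kappa<1$ and let $y$ tend to the real axis. Regard $sy$ as the $N$-th point, and consider a configuration with $m$ points between $0$ and $y$. If $sy$ is the $(l+1)$-th of these, counted from $0$, the integrand has the phase $\omega^{\pm(2l-m+1)}$. The sum over $0\le l<m$ is $\sin\pi\kappa m/\sin\pi\kappa$ for either sign. This gives (\ref{real}) from both sides. The two continuations therefore agree for these $\kappa$, and hence for all $\kappa$. The point $y=0$ is removable by (\ref{psibound}).

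For integer $\kappa$ the outer integral is a multiple of the derivative $\partial_s^{\kappa-1}$ at $s=1$. It equals $y^{\kappa-1}w(y)$ times a polynomial.
\end{proof}

\subsection{Laplace transform}

Put
\[
L_k^\pm(\theta)=\int_0^\infty y^{1-\kappa}\psi_k(\pm y)e^{\pm\theta y}dy,\qquad
\Lambda(\theta)=\frac{\pi}{\Gamma(\nu)}\,\theta^{\nu-1}e^{\theta^2/2-\tau\theta},
\]
and $L^+_{-1}=0$. At $y=0$ we again continue in $\kappa$. The last statement of Lemma~\ref{psi} shows that no pole appears. By (\ref{psibound}) the path may be rotated by any angle less than $\pi/4$. Thus $L_k^\pm$ is holomorphic for $|\arg(\mp\theta)|<3\pi/4$, and in closed subsectors Watson's lemma gives
\begin{equation}\label{watson}
L_k^\pm(\theta)=O(\theta^{\kappa-2})\qquad(\theta\to\infty).
\end{equation}

\begin{prop}
For $\pm\mathrm{Im}\,\theta>0$ we have
\begin{equation}\label{rel}
\Lambda G^N_k=\omega^{\pm k}(L_k^--L^+_{k-1}).
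\end{equation}
\end{prop}

\begin{proof}
By analyticity we may assume that $1/N<\kappa<1$ and that $\theta$ is imaginary. The entry $J_{11}$ is a standard Gaussian variable, independent of the other entries. It equals $\sum\xi_i\lambda_i$, where $\xi$ has the Dirichlet law with parameters $(\kappa,\dots,\kappa)$ and is independent of $\lambda$ \cite{DE}. Hence
\[
G_k^N(\theta)=e^{-\theta^2/2+\tau\theta}\,\mathbb E\big[e^{\theta\sum\xi_i\mu_i};\,n(0)=k\big],
\]
an entire function of order at most two. As in \cite{Mo,W}, we combine the identity $\mathbb E_\xi(y-\sum\xi_i\mu_i)^{-\nu}=\prod(y-\mu_i)^{-\kappa}$ with Hankel's integral. Collapsing the contour onto the real axis gives
\[
\Lambda G^N_k=\int_\R e^{\theta y}\langle\sin\pi\kappa n(y)\rangle_k\,dy\qquad(\mathrm{Re}\,\theta\ge0).
\]
Now substitute
\[
\sin\pi\kappa n=\omega^{\pm k}\sin\pi\kappa(n-k)+\omega^{\pm(k-n)}\sin\pi\kappa k .
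\]
By (\ref{real}) the first term gives the right-hand side of (\ref{rel}). The function $\langle\omega^{\mp n(y)}\rangle_k$ is the boundary value of $\mathbb E[\prod(y-\mu_i)^{-\kappa};\,n(0)=k]$, which is holomorphic and $O((1+|y|)^{-\nu})$ for $\pm\mathrm{Im}\,y>0$. So the second term contributes zero when $\theta\in\pm i\R_{>0}$.
\end{proof}

Formula (\ref{rel}) continues $L_k^-$ to $\C\setminus(-\infty,0]$ and $L^+_{k-1}$ to $\C\setminus[0,\infty)$.

\begin{lem}\label{bounds}
Let $\kappa>1/N$ be real and $k<N-1$.

{\rm(1)} $L^+_k$ is bounded near $\theta=0$.

{\rm(2)} $(L_k^+-\omega^{\mp1}L_k^-)/\Lambda$ is bounded as $\theta\to\infty$ in $\pm\mathrm{Im}\,\theta\ge0$.
\end{lem}

\begin{proof}
(1) The jump of $L_k^+$ on the positive axis is $s_{k+1}\Lambda G^N_{k+1}=O(\theta^{\nu-1})$. Subtract from $L_k^+$ the Cauchy integral of this jump over $(0,1)$, which is bounded near $0$. The difference is holomorphic in $0<|\theta|<1$ and in $\kappa$. For $1/N<\kappa<1$, (\ref{real}) shows that each $L_j^\pm$ is bounded on $\pm\mathrm{Re}\,\theta\le0$. By (\ref{rel}) the difference then has no principal part at $0$. By analyticity this holds for all $\kappa$.

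(2) We treat the upper sign. The numerator is $\int y^{1-\kappa}\psi_k(y)e^{\theta y}dy$, taken from $-\infty$ to $\infty$ above $0$. Let $\eta=\mathrm{Im}\,\theta$ be large and $|\mathrm{Re}\,\theta-\tau|\le\eta/4$. Take as the path the segment from $(-1+i)\eta$ to $(1+i)\eta$, continued along the two diagonals. There $\mathrm{Re}\,y^2\le0$, so $\log|w(sy)|$ is convex in $s$, and the maximum in (\ref{psibound}) is $\max(1,|w(y)|)$. On the segment, both $|w(y)e^{\theta y}|$ and $|e^{\theta y}|$ are at most $|e^{(\theta-\tau)^2/2}|$. Along the diagonals both decrease exponentially. So the quotient has polynomial growth in a sector around the imaginary axis.

By (\ref{watson}) and (\ref{rel}) the quotient has order at most two in the half-plane. It is bounded at both ends of the real axis, where $0\le G_j^N\le1$. We apply the Phragm\'en--Lindel\"of principle first to the two remaining sectors, whose angles are less than $\pi/2$, and then to the half-plane.
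\end{proof}

\subsection{The degeneration}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{key}]
Let $\kappa=a/b$, fix $t$, and make the substitution (\ref{scale}). Define $\Psi_N$ on $V$ by
\[
\g_k\mapsto G_k^N,\qquad \h_k\mapsto L_k^-/\Lambda .
\]
By (\ref{rel}) this respects $\g_0=\h_0$. The values are holomorphic in $x$ off $[1/\varepsilon,\infty)$. We have $\Lambda=\mathrm{const}\cdot e^{-\varphi_N}$, where
\[
\varphi_N(0)=0,\qquad \varphi_N'(x)=\frac{x^2}{1-\varepsilon x}-t .
\]
Thus $\varphi_N\to\varphi$ locally uniformly. On the ray $x=se^{i\gamma}$,
\[
\frac{d}{ds}\mathrm{Re}\,\varphi_N=s^2\,\frac{\cos3\gamma-\varepsilon s\cos2\gamma}{|1-\varepsilon x|^2}-t\cos\gamma .
\]
Hence $|e^{\varphi_N}|\le Ce^{-c|x|^2}$ on the odd rays, and $|e^{-\varphi_N}|\le Ce^{-c|x|^2}$ on $\ell_{\pm2}$ and on $[0,1/\varepsilon)$. The constants do not depend on $N$.

Put $X_0=\Psi_N^{\rm ev}$ and $X_1=x^{2-\kappa}\Psi_N^{\rm od}$, with $\varphi_N$ in place of $\varphi$. The imaginary parts of $x$ and $\theta$ have opposite signs. So for $\pm\mathrm{Im}\,x>0$, (\ref{rel}) gives
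\[
\Lambda\Psi_N(v^k_{\pm1})=L_k^+,\qquad
\Lambda\Psi_N(v^k_{\pm2})=-\omega^{\mp(k+1)}(L_k^+-\omega^{\pm1}L_k^-).
\]
By (\ref{watson}) and Lemma~\ref{bounds}, $X_1$ is bounded on $|x|\ge1$ for each $N$, and it has no jump on $(1/\varepsilon,\infty)$. Likewise $X_0$ is bounded on $S_{\pm2}$, and then on $S_0$ by (\ref{stokes}). Again by (\ref{stokes}), $X_0$ jumps only on the odd rays, by at most $Ce^{-c|x|^2}|X_1|$. Similarly $X_1$ jumps only on the even rays, by at most $Ce^{-c|x|^2}|X_0|$.

We now make the bounds uniform in $N$. Fix a large radius $\varrho$ and let $m_N$ be the maximum of $\|\Psi_N\|$ on $|x|\le2\varrho$. Let $M_0$ be the supremum of $|X_0|$ on the even rays, and $M_1$ that of $|X_1|$ on the odd rays, both for $|x|\ge\varrho$. Cauchy's formula for $X_0(x)/x$ in $|x|>\varrho$ gives
\begin{equation}\label{cauchy}
|X_0(x)|\le C_\varrho m_N+\delta_\varrho M_1\frac{|x|}{\mathrm{dist}(x,\text{odd rays})}\qquad(|x|\ge2\varrho),
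\end{equation}
with constants independent of $N$ and $\delta_\varrho\to0$ as $\varrho\to\infty$. The same holds with the two parities exchanged. Therefore $M_0\le C_\varrho m_N+2\delta_\varrho M_1$ and $M_1\le C_\varrho m_N+2\delta_\varrho M_0$. For large $\varrho$ we get $M_0+M_1\le Cm_N$.

By (\ref{cauchy}), the subharmonic functions $\|\Psi_N/m_N\|^{1/2}$ are bounded in $L^1_{\rm loc}$, hence locally bounded. A subsequence of $\Psi_N/m_N$ thus converges to an entire $\Psi\ne0$, for which $X_0$ and $X_1$ are $O(|x|/\mathrm{dist}(x,\text{rays}))$. By (\ref{stokes}), each piece of $X_0$ and $X_1$ satisfies this bound in a slightly wider sector. The mean value inequality for $|X_i|^{1/2}$ then shows that the pieces are bounded at infinity. So $\Psi\in W_t$.

By Proposition~\ref{irr}(1), $\Psi(\g_0)\neq0$. Since $G_0^N\to G_0\not\equiv0$ on the real axis, $m_N$ has a finite nonzero limit $m$ along the subsequence. Take $\Psi_t=m\Psi$.
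\end{proof}

\section{Lax pairs of the Tracy--Widom distributions}\label{sec:lax}

\subsection{Rational $\beta$}

The operator $\D$ preserves series in $1/x$ of degree at most $0$. Also
\[
e^{-\varphi}\D e^{\varphi}=\kappa\partial_t+\partial_x^2+(x^2-t)\partial_x-(\kappa-2)x
\]
preserves series of degree at most $\kappa-2$. Hence $\kappa^{-1}\D$ is a holomorphic connection on the bundle $(W_t)$.

\begin{prop}\label{flat}
The section $\Psi_t$ is horizontal. For $k<b$, the function $E_k$ is entire and is the constant term of the expansion of $\Psi_t(\g_k)$ on $\ell_0$.
\end{prop}

\begin{proof}
By Proposition~\ref{irr}(1), the coordinates of $\Psi_t$ in a local holomorphic frame can be recovered from the values of $G_0$ at $a$ suitable real points $x$. They are therefore differentiable in $t$. The element $\D\Psi_t\in W_t$ vanishes on $\g_0$ by (\ref{pde}), so it is zero. A horizontal section extends to the whole $t$-plane. The last assertion follows from (\ref{limits}).
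\end{proof}

\begin{proof}[Proof of Theorem~\ref{laxthm}(1)]
The components of $\Psi_t$ form a fundamental system of a scalar equation of order $2b$ with rational coefficients. By Proposition~\ref{irr}(2), their Wronskian has at most $a$ zeros. It remains to find a basis of $\M_t$ that satisfies (\ref{lax}). For $b=1$ see Section~\ref{sec:even}.

Let $b>1$ and let $\alpha$ be the fractional part of $\kappa$. Then $\dim W_t(-1,\alpha-1)=b\alpha$ and $W_t(-2,\alpha-1)=0$. So the leading coefficient of $\Psi^{\rm ev}$ embeds $W_t(-1,\alpha-1)$ in $\C^b$. Choose $b\alpha$ coordinates on which this map is bijective, and let $\Pi$ be the corresponding diagonal projector. Requiring these coordinates to vanish defines a bundle with Euler characteristic $0$ and no sections. This bundle is $\mathcal O(-1)^{2b}$, also for nearby $t$. After a twist by $\mathcal O(1)$ we obtain a basis of $\M_t$, forming the rows of a matrix
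\[
Y\sim\hat Y\,\diag(x^{-\Pi},\,x^\alpha e^\varphi I_b),\qquad \hat Y=I+O(x^{-1}).
\]

Write $\hat Y\diag(0,I_b)\hat Y^{-1}=\sum_{j\geq0}\Pi_jx^{-j}$. The matrices $Y_xY^{-1}$ and $Y_tY^{-1}$ are entire in $x$. Hence they equal $(x^2-t)\Pi_0+x\Pi_1+\Pi_2$ and $B=-x\Pi_0-\Pi_1$. Since $\sum\Pi_jx^{-j}$ is a projector, $\Pi_1$ has only off-diagonal blocks, say $-U$ and $-R$, and the diagonal blocks of $\Pi_2$ are $UR$ and $-RU$. The $t$-derivative of this projector is its commutator with $B$, which gives the off-diagonal blocks $-U'$ and $R'$ of $\Pi_2$. This is (\ref{lax}), and $\Psi_t=\mathbf pY$.
\end{proof}

\begin{rem}
The exponents of $Y$ give $UR'-U'R=-\Pi$ and $RU'-R'U=\alpha$. Where $U$ is invertible, $Q(t)=-(U'U^{-1})(-t)$ and $P(t)=(UR)(-t)$ satisfy
\[
Q'=2P-Q^2-t,\qquad P'=PQ+QP+\alpha,\qquad [P,Q]=\Pi-\alpha .
\]
For odd $\beta$ this is the four-dimensional system $H^{\rm Mat}_{\rm II}$ of \cite{K} with $\alpha=\zeta=\frac12$. The Laplace transform of \cite[Section 4]{K} relates (\ref{lax}) to the ramified system of pattern $\frac52+1$. Lax pairs of higher rank that are attached to a rational number and have a two-dimensional moduli space also occur in the work of Rains \cite{Ra}. \qed
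\end{rem}

\subsection{Even $\beta$}\label{sec:even}

We recall the following facts from \cite{BR,Ba,BV}. Let $(f,g)^{\mathsf T}$ be the solution of (\ref{lax}) with $U=R=u$ and $f(t,0)=g(t,0)=e^{-\int_t^\infty u}$. Then $g(t,x)=e^\varphi f(t,-x)$, and $G_0=F_2(t)f$ for $\kappa=1$. In particular $f$ increases in $x$ from $0$ to $1$.

\begin{proof}[Proof of Theorem~\ref{eventhm}]
All integers $\kappa$ have the same $\M_t$. By the case $\kappa=1$ and Proposition~\ref{irr}(1), evaluation at $\g_0$ identifies $\M_t$ with the module generated by $f$. This module is $\C[x]f\oplus\C[x]g$, because $f_{xx}+(t-x^2)f_x=-ug-\sigma f$. This supplies the basis needed for Theorem~\ref{laxthm}(1), and shows that $G_0=pf+rg$ with polynomials $p,r$ in $x$.

On $\ell_0$ we have $f=1-\sigma/x+\cdots$. Also $g/f\sim\rho$, since this ratio tends to $0$ and solves $\rho_t=u-x\rho-u\rho^2$. As $G_0\to Z:=E_0(t)$ there, $p=Z-[r\rho]_+$. On the negative axis $g\sim e^\varphi$ and $f=O(e^\varphi/x)$, so $\Psi_t\in W_t$ gives $\deg r\le\kappa-2$.

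The constant term of (\ref{pde}) on $\ell_0$ says that $-\kappa Z'$ is the coefficient of $1/x$ in $G_0$. This is the first equation of (\ref{even}). From (\ref{lax}) we compute
\[
\D f=(\kappa-1)ug-\sigma f,\qquad \D g=(\kappa-1)uf-\big((\kappa-2)x+\sigma\big)g .
\]
The vanishing of the coefficient of $g$ in $\D(pf+rg)$ is the second equation.

Next we evaluate at $x=-\sqrt t-i/t$, $0\le i\le\kappa-2$, for large $t$. There $g\ge\frac12e^{\frac23t^{3/2}}$, while $0\le f,G_0\le1$ and $|p|\le1+t^Cu\|r\|$. Interpolation gives $\|r\|\le t^Ce^{-\frac23t^{3/2}}(1+u\|r\|)$. This is the required decay, and $Z\to1$ because $F_\beta$ is a distribution function.

For uniqueness put $x=\sqrt t\,\xi$ and expand $r$ in the basis $(\xi-1)^j(\xi+1)^{\kappa-2-j}$. Then (\ref{even}) takes the form $\kappa X'=\sqrt t\,(D+o(1))X$, where $D$ is diagonal with entries in $[2-\kappa,\kappa-2]$. Every nonzero solution therefore satisfies
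\[
\|X\|\ge\exp\Big(-\Big(\frac{\kappa-2}{\kappa}+o(1)\Big)\frac23t^{3/2}\Big).
\]
The difference of two solutions as in the theorem is $O(t^Ce^{-\frac23t^{3/2}})$; for $Z$ this follows from the first equation. So the difference is zero.
\end{proof}

\begin{eg}
For $\beta=4$ we get $2Z'=\sigma Z-ur_0$ and $2r_0'=\sigma r_0-uZ$, which gives the formula of Tracy and Widom. For $\beta=6$ we get
\[
\Big(3\frac{d}{dt}-\sigma\Big)\begin{pmatrix}Z\\r_0\\r_1\end{pmatrix}
=\begin{pmatrix}0&-u&u'\\-2u&0&t+4u^2\\0&1&0\end{pmatrix}
\begin{pmatrix}Z\\r_0\\r_1\end{pmatrix}.
\]
Expansion at $t=+\infty$ yields $1-Z\sim e^{-\frac43t^{3/2}}/(512\pi t^{9/2})$, in agreement with the tail formula in \cite{BN}. \qed
\end{eg}

\subsection{Irrational $\beta$}

\begin{proof}[Proof of Theorem~\ref{laxthm}(2)]
Suppose that there is such a Lax pair. For generic $t$, the derivatives of $G_0$ then generate an integrable connection of finite rank, rational in $x$. Let $\Phi$ be the image of the generator $G_0$ under a solution of this connection, actual or formal. Then $\D\Phi=0$.

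At a finite point $x_0(t)$, the term $\partial_x^2\Phi$ dominates in (\ref{pde}). It excludes an exponential factor. It also excludes a lowest term among those that are not nonnegative integer powers of $x-x_0$. Thus all solutions are entire in $x$.

At infinity, take a formal solution, and replace it by its top coefficient in $\log x$, which again solves (\ref{pde}). With $S=\Phi_x/\Phi$ we have
\[
\kappa\Phi_t/\Phi+S_x+S^2+(t-x^2)S=0.
\]
Comparing degrees gives either $S=o(1/x)$ or $S\sim x^2$. In the second case, the same comparison for $x^{2-\kappa}e^{-\varphi}\Phi$ gives $S=\varphi'+(\kappa-2)/x+o(1/x)$.

Let $m$ be the multiplicity of $e^\varphi$. Then $m\ge1$, since $G_0$ is not a polynomial in $x$. The Wronskian is $e^{m\varphi}$ times a polynomial, while its formal exponent lies in $m\kappa+\mathbb Q$. So $\kappa$ is rational.
\end{proof}

\section{Reduction to the second Painlev\'e equation}\label{sec:red}

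We use the variable $T=b^{2/3}t$. Let $\Omega$ be the algebraic closure of the field of meromorphic germs in $T$ at a real point. The family $\M_t$ defines an irreducible connection $\M$ over $\Omega[x]$.

Irreducible connections with a prescribed formal type have a coarse moduli space, whose tangent space is $H^1(\mathbb P^1,j_{!*}\mathrm{End}\,\M)\subset H^1_{\rm dR}(\mathbb A^1,\mathrm{End}\,\M)$. Its dimension is $2$ minus the index of rigidity; see \cite{BE,Ar}. We work over $k_0=\overline{\C(T)}$. In our case $\mathrm{End}\,\M$ has rank $4b^2$ and irregularity $6b^2$, and it has $2b^2$ independent formal horizontal sections. So the index is $0$, and the moduli space has dimension two.

Let $K_\kappa\subset\Omega$ be the algebraic closure of the residue field of the point $\M$. It is the smallest algebraically closed field containing $k_0$ over which $\M$ is defined. We have
\begin{equation}\label{K}
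\mathrm{tr.deg}\,K_\kappa/k_0\le2,\qquad K_{\kappa+1}=K_\kappa .
\end{equation}

\begin{prop}\label{field}
{\rm(1)} $K_\kappa$ is a differential field, and $E_0,\dots,E_{b-1}$ satisfy a common linear equation of order at most $ab$ over it.

{\rm(2)} $K_\kappa$ is algebraic over a subfield of the differential field $k_0\langle Z_\kappa\rangle$ generated by $Z_\kappa=E_0+\dots+E_{b-1}$.
\end{prop}

\begin{proof}
(1) Choose a basis of $\M$ in which the matrix $A$ of $\partial_x$ is defined over $K_\kappa$. Consider the equations
\[
\delta A-B_x+[A,B]=0,\qquad \delta t=1,
\]
for a $\C$-derivation $\delta:K_\kappa\to\Omega$ and a matrix $B$ over $\Omega[x]$. They are linear with coefficients in $K_\kappa$, and they have a solution with $\delta=\partial_t$. The difference of two solutions $\delta$ is a tangent vector to the moduli space with zero class in $H^1_{\rm dR}$. So $\delta$ is unique. Hence $\partial_tK_\kappa\subset K_\kappa$, and $B$ can be chosen over $K_\kappa$. By irreducibility, this choice changes the action of $\partial_t$ on $\M$ only by adding a scalar.

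The space $W\subset\M$ given by the $W_t$ is described by formal conditions at infinity, so it is defined over $K_\kappa$. So is the $b$-dimensional space $H$ of formal horizontal sections of $\partial_x$, and so is the map $\pi:W\to H$ that takes the constant term. The space $W$ carries the connection $\kappa^{-1}\D$, and $H$ carries $\partial_t$. A scalar added to $\partial_t$ cancels in $\mathrm{Hom}(W,H)$, which is therefore a differential module of rank $ab$ over $K_\kappa$.

Thus $\pi$ is annihilated by an operator of order at most $ab$ over $K_\kappa$. By Proposition~\ref{flat}, $E_k$ is the matrix coefficient of $\pi$ between the horizontal vector $\Psi_t$ and the horizontal linear form on $H$ given by $\g_k$. The same operator therefore annihilates $E_k$.

(2) Let $\sum Z_jx^{-j}$ be the expansion of $G_0+\dots+G_{b-1}$ on $\ell_0$, so that $Z_0=Z_\kappa$. Proposition~\ref{flat} gives
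\begin{equation}\label{rec}
(j+1)Z_{j+1}=-\kappa\,\partial_tZ_j+t(j-1)Z_{j-1}-(j-1)(j-2)Z_{j-2}.
\end{equation}
So all $Z_j$ lie in $k_0\langle Z_\kappa\rangle$. By irreducibility, this series generates a module isomorphic to $\M$. Hence $\M$ is defined over that field.
\end{proof}

We use the theorem of Umemura and Watanabe \cite{UW}: for every differential field $L\supset\C(T)$ and every solution of $u''=Tu+2u^3$, the transcendence degree of $L(u,u')$ over $L$ is $0$ or $2$. The Hastings--McLeod solution is not algebraic, so $K=\overline{\C(T,u,u')}$ has transcendence degree two over $k_0$. The next lemma is a standard consequence of their theorem.

\begin{lem}\label{um}
If $L\supset\C(T)$ is algebraically closed and $u$ is algebraic over a Picard--Vessiot extension $L'$ of $L$, then $u\in L$.
\end{lem}

\begin{proof}
Let $L''$ be a copy of $L'$ that is free from $L'$ over $L$. Then $L'L''$ is generated over $L''$ by finitely many constants. If $u\notin L$, then $(u,u')$ has transcendence degree $2$ over $L''$ and $0$ over $L'L''$. Adjoining the constants one at a time, we meet the value $1$, which is impossible.
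\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{flat} and~\ref{field}(1), it suffices to prove $K_\kappa=K$. By (\ref{K}) it is enough that $u\in K_\kappa$.

For $\kappa=1$ we have $u^2=-(\log E_0)''$. So $u$ is algebraic over a Picard--Vessiot extension of $K_1$, and Lemma~\ref{um} applies.

Suppose that $K_{1/\kappa}=K$. By Theorem~\ref{dual} below, $Z_\kappa=Z_{1/\kappa}$ as functions of $T$. By Proposition~\ref{field}(2) for $1/\kappa$, $u$ is algebraic over $k_0\langle Z_\kappa\rangle$. By Proposition~\ref{field}(1), this field lies in a Picard--Vessiot extension of $K_\kappa$. Lemma~\ref{um} gives $K_\kappa=K$.

The set of $\kappa$ with $K_\kappa=K$ thus contains $1$ and is stable under $\kappa\mapsto\kappa+1$ and $\kappa\mapsto1/\kappa$. By Euclid's algorithm it contains all positive rationals.

Finally, the coefficients of the equation lie in a finite extension of $\C(T,u,u')$. So the derivatives of $(E_0,\dots,E_{b-1})$ span a space of finite dimension over $\C(T,u,u')$. This gives the last assertion.
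\end{proof}

\appendix
\section{The duality between $\kappa$ and $1/\kappa$}\label{sec:dual}

For $a=1$ the following result is Forrester's decimation theorem \cite{Fo}. We deduce the general case from the two screening charges of Dotsenko and Fateev \cite{DF}.

\begin{thm}\label{dual}
Let $\lambda$ be the Gaussian ensemble with $\kappa=a/b$ and $N=bm-1$. Let $\lambda'$ be the one with parameter $b/a$ and $N=am-1$. Then $(\sqrt b\,\lambda_{bi})_{1\le i<m}$ and $(\sqrt a\,\lambda'_{ai})_{1\le i<m}$ have the same law. Consequently $Z_\kappa=Z_{1/\kappa}$ as functions of $T$.
\end{thm}

\begin{proof}
For $0=x_0<\dots<x_m$ and $e_0,\dots,e_m>0$ put
\[
I_\kappa(x;e)=\prod_{i<j}(x_j-x_i)^{e_ie_j/2\kappa}\int|\Delta(y)|^{2\kappa}\prod_{i,l}|y_l-x_i|^{e_i}\,dy ,
\]
with $b-1$ of the variables $y_l$ in each interval $(x_{i-1},x_i)$. Put $e'=(e+2)/\kappa-2$. We claim that, for $e_i,e_i'>0$ and generic $e_0$,
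\begin{equation}\label{blocks}
I_\kappa(x;e)=\mathrm{const}\cdot I_{1/\kappa}(x;e').
\end{equation}

First replace the $i$-th group of variables by $b-1$ variables on nested loops that start and end at $x_i$ and encircle $[0,x_i)$. We shrink the loops onto the real axis one at a time, beginning with the innermost. If an interval already contains $n$ variables, each bank of the next loop contributes there a factor $\sum_{l=0}^n\omega^{\pm2l}$, up to a phase. This factor is zero for $n=b-1$ and nonzero for $n<b-1$. So the intervals are filled in order, each with $b-1$ variables. The phases of the two banks differ by $e^{2\pi i(e_0+\mathrm{const})}$. Hence, for generic $e_0$, the loop integral is a nonzero multiple of $I_\kappa$.

The loop integral is a matrix element of a product of screened vertex operators \cite{Fe}. These are primary fields of the Virasoro algebra with central charge $13-6(\kappa+1/\kappa)$. The $i$-th field has weight $h_\kappa(e_i)$ and maps the Fock module of weight $h_\kappa(f_{i-1})$ to that of weight $h_\kappa(f_i)$, where
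\[
h_\kappa(e)=\frac{e(e+2-2\kappa)}{4\kappa},\qquad f_0=e_0,\qquad f_i=f_{i-1}+e_i+2\kappa(b-1).
\]
For generic $e_0$ these Fock modules are irreducible Verma modules. A primary field between two such modules is determined by the three weights, up to a scalar. Now
\[
h_{1/\kappa}(e')=h_\kappa(e),\qquad f_i'=f_{i-1}'+e_i'+2(a-1)/\kappa ,
\]
the second identity because $a=b\kappa$. Both sides of (\ref{blocks}) thus have the same central charge and the same weights. This proves the claim.

Take $x_m=1$, $e_0=e_m=e$, and $e_i=2\kappa$ for $0<i<m$, so that $e_i'=2/\kappa$ for these $i$. Consider $bm-1$ points of $[0,1]$ with density proportional to $|\Delta(y)|^{2\kappa}\prod(y_l(1-y_l))^e$. Up to a constant, $I_\kappa$ is the joint density of every $b$-th point. Similarly $I_{1/\kappa}$ is the joint density of every $a$-th point of the ensemble with parameters $(am-1,1/\kappa,e')$. Put $y=\frac12+\lambda/\sqrt{8e}$ and let $e\to\infty$ through generic values. Since $e'/e\to b/a$, we obtain the first assertion.

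By (\ref{scale}), the threshold for $\sqrt b\,\lambda_b$ is
\[
\sqrt b\,\tau=2\sqrt{abm}+(abm)^{-1/6}\,(T+o(1)),
\]
which is symmetric in $a$ and $b$. As $Z_\kappa$ is the limit of the probability that $\lambda_b\le\tau$, the second assertion follows.
\end{proof}

\end{document}
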